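# The Kapustin–Witten equations on the three-sphere: classification, and solutions for the unknot and the Hopf link

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that He's two rotationally invariant solutions are the only $SU(2)$ Nahm pole solutions of the Kapustin–Witten equations on $S^3\times(0,\infty)$. The proof gives a sharp bound on the instanton number for every compact simple gauge group. Starting a degree argument from this classification, we construct solutions with knot singularities along the unknot and the Hopf link, with arbitrary colours. Their instanton numbers are the exponents predicted by Chern–Simons theory.

## 1. Introduction

Witten [W2] conjectured that the coefficients of the Jones polynomial count solutions of
$$F_A-\Phi\wedge\Phi=\star d_A\Phi,\qquad d_A^*\Phi=0 \tag{KW}$$
on $Y\times(0,\infty)$, where $Y=\mathbb R^3$ or $S^3$. The solutions have a Nahm pole at $y=0$ and a further singularity along the link. They are graded by the instanton number $k$.

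The best previous results are the following.

* On $\mathbb R^3$ with no knot the solution is unique (Mazzeo–Witten [MW1]). For a straight line there is Witten's model solution [W2]; see also [MW2, HM1, T2].
* On $S^1\times\Sigma$, with links parallel to $S^1$, solutions are $S^1$-invariant and are described by Higgs bundles (He–Mazzeo [HM1, HM2]).
* On $S^3$ with no knot, He [H1] found two solutions and raised the question of their uniqueness. Leung and Takahashi [LT] proved a uniform energy bound. Taubes [T1] proved compactness whenever $\mathrm{Ric}>0$.

To my knowledge, the solutions on $S^3$ had not been classified, and no solution was known for any closed knot in $S^3$ or $\mathbb R^3$.

Let $\omega$ be the Levi-Civita connection of the unit sphere and $e$ its soldering form. He's solutions are
$$(A,\Phi)=(\omega\pm ue,\ ve),\qquad u=\frac{2T^2}{3-T^2},\quad v=\frac{1-u}{T},\quad T=\tanh y. \tag{1.1}$$
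They give solutions for any compact simple $G$ through its principal $\mathfrak{su}(2)$. Let $\iota$ be the Dynkin index of that subalgebra. For $SU(N)$, $\iota=N(N^2-1)/6$.

**Theorem A.**

1. *Every Nahm pole solution on the round $S^3\times(0,\infty)$ with group $G$ has $|k|\le\iota/2$. Equality holds only for (1.1).*
2. *For $G=SU(2)$ or $SO(3)$, the two solutions (1.1) are the only Nahm pole solutions up to gauge, and they are infinitesimally rigid. For $SO(3)$ they are also the only solutions over every spherical space form.*

No symmetry is assumed here. For the next theorem, let $L=L_1\cup L_2\subset S^3\subset\mathbb C^2$ be the Hopf link, with $L_1=\{z_2=0\}$ and $L_2=\{z_1=0\}$.

**Theorem B.** *For all integers $m,n\ge1$ there are two smooth $SO(3)$ solutions of (KW) on the round $S^3\times(0,\infty)$ with the following properties.*

1. *They converge exponentially to the trivial flat connection as $y\to\infty$.*
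2. *They have a Nahm pole along $S^3\setminus L$: in a suitable gauge, $(A-\omega,\Phi-e/y)=O(y^{-3/4})$ locally uniformly there.*
3. *Their rescalings at any point of $L_1\times\{0\}$ converge to Witten's model knot solution for the $m$-dimensional representation of $SU(2)$. The convergence is modulo gauge, and smooth on compact subsets of the open half-space. The same holds along $L_2$ with $n$ in place of $m$.*
4. *Their instanton numbers are $mn/2$ and $-mn/2$.*

Colour $1$ means no knot, so $(m,n)=(2,1)$ is the unknot of the ordinary Jones polynomial. The Chern–Simons invariant of $(S^3,L)$ is proportional to
$$q^{mn/2}-q^{-mn/2}=(q^{1/2}-q^{-1/2})\,J_{m,n}(L),$$
where $J_{m,n}$ is the coloured Jones polynomial [W1]. Theorem B thus produces a solution for each monomial. Theorem A shows that for the empty link there are no other solutions.

I do not prove uniqueness in Theorem B, and I do not determine signs. Property 3 is the knot condition in the scaling-limit form of [LT, Definition 2.1]; no rate of convergence at the link is claimed.

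Theorem A rests on a new sum-of-squares identity. For Theorem B we deform the round metric to the orbifold $S^3/(\mathbb Z_n\times\mathbb Z_m)$, follow the solution by degree theory, and lift the limit back to $S^3$. The knot singularities form in this limit.

## 2. Conventions and known facts

Normalise the inner product on $\mathfrak g$ so that a long-root $\mathfrak{su}(2)$ has an orthonormal basis with $[t_i,t_j]=\epsilon_{ijk}t_k$. Thus $\mathfrak{so}(3)$ is $\mathbb R^3$ with the cross product. Unless stated otherwise, $\nabla$ is the covariant derivative along $Y$ and $\Delta$ is the analyst's Laplacian on $Y\times(0,\infty)$.

Let $Y$ be closed with $\mathrm{Ric}\ge c>0$. A *Nahm pole solution* satisfies the boundary condition of [MW1] for the principal embedding, and has $\Phi\to0$ uniformly as $y\to\infty$. By [MW1, H3], in a gauge with $A_y=0$,
$$A=\omega+O(y^{3/2}),\qquad \Phi=e/y+O(y^{1/2}), \tag{2.1}$$
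together with all derivatives along $Y$. Here $[e_i,e_j]=\epsilon_{ijk}e_k$. The $dy$ component of $\Phi$ vanishes by the maximum principle [T1, Lemma 2.2], and we write $\Phi=\phi$.

In an oriented orthonormal frame put
$$E_i=F_{yi},\qquad B_i=\tfrac12\epsilon_{ijk}F_{jk},\qquad P_i=\tfrac12\epsilon_{ijk}[\phi_j,\phi_k].$$
The equations and the instanton number are
$$E=\operatorname{curl}_A\phi,\quad \nabla_y\phi=B-P,\quad \operatorname{div}_A\phi=0,\qquad k=-\frac1{8\pi^2}\int\langle E,B\rangle. \tag{2.2}$$
They imply the standard second-order equations [T1, §2]
$$\tfrac12\Delta|\phi|^2=|\nabla\phi|^2+|\nabla_y\phi|^2+2|P|^2+\mathrm{Ric}(\phi,\phi),\qquad \nabla^\mu F_{\mu i}=[\phi_k,\nabla_i\phi_k]. \tag{2.3}$$
Let $\gamma_{ij}=\langle\phi_i,\phi_j\rangle$, and let $S$ be the symmetric part of $\nabla\phi$. Commuting derivatives gives
$$\nabla_i\nabla_j\gamma_{ij}=|\nabla\phi|^2-|E|^2+\mathrm{Ric}(\phi,\phi)+2\langle B,P\rangle,\qquad |\nabla\phi|^2=|S|^2+\tfrac12|E|^2. \tag{2.4}$$

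By (2.3), $\Delta|\phi|\ge c|\phi|$. Hence
$$\sup_Y|\phi|(\cdot,y)\le e^{-\sqrt c\,(y-1)}\sup_Y|\phi|(\cdot,1)\qquad(y\ge1). \tag{2.5}$$
Integrating (2.3) against a cutoff bounds the local $L^2$ norms of $\nabla\phi$, $P$ and $F$ by that of $\phi$. We call this the Caccioppoli inequality.

For $G=SO(3)$ we use two published results.

**(I) Interior estimates** [T1, Proposition 2.1]. If $|\phi|\le\Lambda$ on a unit ball of bounded geometry, then $F$, $\phi$ and all their covariant derivatives are bounded on the half ball in terms of $\Lambda$. Together with (2.5) and interpolation, this gives exponential convergence to a flat connection as $y\to\infty$.

**(II) Boundary theory** [MW1, §5; M]. The gauge-fixed linearisation of (KW) is an elliptic edge operator with indicial roots $\pm1,\pm2$. Its normal operator is invertible for weights $\lambda\in(-1,1)$. It therefore has a boundary parametrix on scale-invariant Hölder spaces with weight $y^\lambda$. Perturbations of size $O(y^{-1+\varepsilon})$ solving the linear or nonlinear gauge-fixed equations are polyhomogeneous, of order $y$ up to logarithms.

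## 3. The classification

Let $Y=S^3$, and write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ product and norm on a slice. The functions in (1.1) satisfy $u'=2uv$ and $v'=u^2-1-v^2$. Put
$$\mu=\frac{u^2-1}{v},\qquad s=-\frac{\mu+2u}{v}=\frac{T^2(3-T)}{3(1+T)}.$$
Then $0<s<1/3$, because $1+T-3T^2+T^3=(1-T)(1+2T-T^2)$. Also
$$v'=v(\mu-v),\qquad \mu'=4u^2-\mu(\mu-v),\qquad s'=2us-2\mu s-2\mu-6u. \tag{3.1}$$

For any solution define
$$X_1=P-v\phi,\qquad X_2=B-\mu\phi,\qquad X_3=\operatorname{curl}_A\phi-2u\phi,$$
$$x_j=(\phi,X_j),\qquad \mathcal F=-2s\,x_1+2x_2+(1+s)x_3 .$$

**Proposition 3.1.** *We have $\mathcal F'=\mathcal Q$, where*
$$\mathcal Q=6s\|X_1-\tfrac13X_2\|^2+\tfrac{2(3-s)}3\|X_2\|^2+2(1+s)(X_2,X_3)+\tfrac{3-s}2\|X_3\|^2+(1+s)\|S\|^2 .$$
*This is a positive definite quadratic form in $(X_1,X_2,X_3,S)$.*

*Proof.* From (2.2) and the Bianchi identity $\nabla_yB=\operatorname{curl}_AE$,
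$$(\phi,\phi)'=2(\phi,B-P),\qquad (\phi,P)'=3(P,B-P),$$
$$(\phi,B)'=(B,B-P)+\|E\|^2,\qquad (\phi,E)'=2(B,E).$$
Substitute the definitions of the $X_j$. By (3.1) all multiples of $\|\phi\|^2$ cancel, leaving
$$\begin{aligned}
x_1'&=(3\mu-4v)x_1+vx_2+3(X_1,X_2-X_1),\\
x_2'&=\mu x_1-vx_2+4ux_3+(X_2,X_2-X_1)+\|X_3\|^2,\\
x_3'&=4ux_1+2\mu x_3+2(X_2,X_3).
\end{aligned}$$
Since $\mathrm{Ric}=2$, the integral of (2.4) reads
$$0=2\mu x_1+2vx_2-2ux_3+2(X_1,X_2)-\tfrac12\|X_3\|^2+\|S\|^2. \tag{3.2}$$
Add $(1+s)$ times (3.2) to $\mathcal F'$. The coefficients of $x_1,x_2,x_3$ are respectively
$$-2\big[s'-2\mu+2\mu s-4sv-2u(1+s)\big],\qquad 0,\qquad s'+2\mu(1+s)+6u-2us .$$
They vanish by (3.1) and $sv=-\mu-2u$. The remaining terms sum to $\mathcal Q$. The form in $(X_2,X_3)$ has determinant $(3-s)^2/3-(1+s)^2\ge 16/27$. ∎

*Proof of Theorem A, apart from rigidity.* By (2.5) and the Caccioppoli inequality, $\mathcal F$ and $(\phi,E)$ tend to zero along a sequence $y\to\infty$.

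As $y\to0$, (2.1) gives $x_1=O(y^{-3/2})$ and $x_2=O(y^{1/2})$, while $s=O(y^2)$. Moreover
$$(\phi,E)\to-2\int_0^\infty(B,E)\,dy=16\pi^2k,\qquad 2u\|\phi\|^2\to\tfrac43\|e\|^2=8\pi^2\iota .$$
Therefore
$$16\pi^2\Big(\frac\iota2-k\Big)=\int_0^\infty\mathcal Q\,dy\ \ge 0. \tag{3.3}$$

If $k=\iota/2$, all $X_j$ vanish. Then $\phi'=(v'/v)\phi$ and $A'=2u\phi$ in the gauge (2.1). The boundary values force $\phi=ve$ and $A=\omega+ue$.

Pulling back by a reflection of $S^3$ and changing the sign of $\phi$ preserves the problem. This operation reverses $k$ and exchanges the two solutions (1.1). Part 1 follows.

For $SU(2)$ or $SO(3)$, $k$ is the difference between the Chern–Simons invariants of $\omega$ and of a flat connection on $S^3$. So $k$ is independent of the solution modulo $\mathbb Z$, that is, $k\in\frac12+\mathbb Z$. Since $|k|\le\frac12$, equality always holds. For a space form, apply the same argument to the lift to $S^3$. ∎

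## 4. Infinitesimal rigidity

From now on $G=SO(3)$. Write a variation of $(A,\Phi)$ as $(\alpha+\alpha_ydy,\ \beta+\beta_ydy)$, and put $(\phi\times\alpha)_i=\epsilon_{ijk}[\phi_j,\alpha_k]$. The gauge-fixed linearisation $\mathcal D$ at a solution has components
$$\begin{aligned}
R_1&=\nabla_y\alpha-\nabla\alpha_y-\operatorname{curl}\beta-\phi\times\alpha+[\phi,\beta_y],&
R_3&=\nabla_y\beta_y+\operatorname{div}\beta+[\alpha_i,\phi_i],\\
R_2&=\nabla_y\beta-\nabla\beta_y-\operatorname{curl}\alpha+\phi\times\beta+[\alpha_y,\phi],&
R_4&=\nabla_y\alpha_y+\operatorname{div}\alpha+[\phi_i,\beta_i].
\end{aligned}$$
Here $R_4=0$ is the gauge condition. The operator $(\alpha,\beta,\alpha_y,\beta_y)\mapsto(-R_2,R_1,R_3,-R_4)$ is formally self-adjoint (compare [MW1]).

**Proposition 4.1.** *At the solutions (1.1), $\mathcal D$ has no kernel among fields that are $O(y^{-1+\varepsilon})$ at $0$ and decay exponentially at $\infty$.*

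*Proof.* By reflection we may take $c_0=(\omega+ue,ve)$. By (II), a kernel element and its derivatives along $Y$ are $O(y^{3/4})$. The component $\beta_y$ satisfies $\nabla^\mu\nabla_\mu\beta_y=-[\phi_i,[\phi_i,\beta_y]]$ (see [MW2, §4.1]), so it vanishes by the maximum principle. Remove $\alpha_y$ using the bounded gauge parameter $\int_0^y\alpha_y$, and call the result $\dot c=(\alpha,\beta)$. It is still $O(y^{3/4})$.

For arbitrary pairs $(A,\phi)$ on $S^3$, put
$$\mathcal G=\mathcal F+2\,\mathrm{CS}(A)-(\phi,\operatorname{curl}_A\phi),\qquad d\,\mathrm{CS}=(B,\cdot).$$
The added term is constant along the vector field $\mathcal V=(\operatorname{curl}_A\phi,\ B-P)$. Without the constraint, the left side of (3.2) becomes $\|\operatorname{div}\phi\|^2$. The proof of Proposition 3.1 therefore gives
$$\partial_y\mathcal G+d\mathcal G(\mathcal V)=\mathcal Q-(1+s)\|\operatorname{div}\phi\|^2. \tag{4.1}$$

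We claim that $d\mathcal G=0$ at $c_0(y)$. The gradient is $SO(4)$-invariant, so it suffices to vary $a,b$ in $(\omega+ae,be)$. At $(u,v)$ the two partial derivatives are $\pm2v(sv+\mu+2u)\|e\|^2=0$.

The path $c_0+\epsilon\dot c$ solves (2.2) up to $O(\epsilon^2)$, and $d\mathcal G=O(\epsilon)$ along it. By (4.1), the $\epsilon^2$ coefficient $\mathcal G_2$ of $\mathcal G$ satisfies
$$\mathcal G_2'=\mathcal Q(\dot X_1,\dot X_2,\dot X_3,\dot S).$$
At $0$ we have $\mathcal G_2=O(y^{1/2})$. At $\infty$ we have $\mathcal G_2\to0$, because $\alpha$ is bounded while $v$, $\beta$ and $\operatorname{curl}\alpha$ decay. Hence all $\dot X_j$ vanish.

In terms of matrices, $\dot X_1=v(\operatorname{tr}\beta-\beta^{T}-\beta)$. So $\beta$ is antisymmetric, and we can remove it by an infinitesimal gauge transformation. Then $\dot X_3=v(\operatorname{tr}\alpha-\alpha^T)$ gives $\alpha=0$, and $R_2=0$ gives $\alpha_y=0$.

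The original field is therefore $(d_Af,[\phi,f])$, with $f$ bounded and $f=O(y^{7/4})$ at $0$. Pairing $R_4=0$ with $f$ and integrating by parts shows that the field vanishes. ∎

This completes the proof of Theorem A.

## 5. A priori estimates with torus symmetry

Fix $m,n$; constants may depend on them. Use coordinates $(\cos\theta\,e^{i\alpha_1},\sin\theta\,e^{i\alpha_2})$ on $S^3$. For $t\ge0$ set
$$g_t=d\theta^2+h_1^2d\alpha_1^2+h_2^2d\alpha_2^2,\qquad h_1=f_n(\cos\theta),\quad h_2=f_m(\sin\theta),$$
$$f_j(x)=\frac xj+\Big(1-\frac1j\Big)\frac{\tanh tx}{t}.$$
These are smooth metrics, uniformly equivalent to the round metric $g_0$. We have $|h_j'|\le1$, $h_1'h_2'\le0$ and $-h_j''/h_j\ge1/\max(m,n)$. Hence $\mathrm{Ric}\ge1/\max(m,n)$.

As $t\to\infty$, $h_1\to n^{-1}\cos\theta$ and $h_2\to m^{-1}\sin\theta$, smoothly away from $L$.

Put $\xi_j=\partial_{\alpha_j}$ and use the oriented frame $(e_1,e_2,e_3)=(\xi_1/h_1,\ \xi_2/h_2,\ \partial_\theta)$. Consider a Nahm pole solution for $g_t$ on the bundle $TS^3$ that is invariant under the natural torus action. Let $\psi_j=A(\xi_j)$ in an invariant gauge. This is a globally defined section, and
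$$F(\cdot,\xi_j)=d_A\psi_j,\qquad \nabla_{\xi_j}\phi_k=[\psi_j,\phi_k]-\phi(\nabla_k\xi_j). \tag{5.1}$$
For the Levi-Civita connection these sections are $\psi_1^0=h_1'e_2$ and $\psi_2^0=-h_2'e_1$.

**Lemma 5.1.** $|\psi_j|\le1$.

*Proof.* Drop the index on $\psi,\xi,h$. The form $h^{-2}\xi^\flat=d\alpha_j$ is closed, so (2.3) and (5.1) give
$$h^2\nabla^\mu(h^{-2}\nabla_\mu\psi)=[\phi_k,\nabla_\xi\phi_k].$$
Let $\phi^\perp$ be the part of $\phi$ orthogonal to $\psi$. The term involving $\nabla\xi$ contributes $\pm2h'\langle\psi,[\phi_3,\phi_j]\rangle$ to the inner product with $\psi$. Hence
$$\tfrac12h^2\nabla^\mu(h^{-2}\nabla_\mu|\psi|^2)\ge|d_A\psi|^2+|\psi|\,(|\psi|-|h'|)\,|\phi^\perp|^2. \tag{5.2}$$
On the axis $\xi=0$, $\psi$ generates the isotropy action, so $|\psi|=1$. As $y\to0$, $|\psi|\to|h'|\le1$. As $y\to\infty$, $d_A\psi\to0$, so $|\psi|\to1$. The strong maximum principle excludes a maximum greater than $1$. ∎

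**Proposition 5.2.** *There is $\Lambda$, independent of $t$ and of the solution, such that $y|\phi|\le\Lambda$.*

*Proof.* Let $N=\sup y|\phi|<\infty$. By (2.5) there is a point $(x_0,y_0)$ with $y_0\le1$ at which $y|\phi|\ge N/C$. Rescale so that $y_0=1$. Let $D$ be the ball of radius $1/2$ about $x_0$ in the rescaled round metric.

Since $|\phi|$ is subharmonic and the metrics are uniformly equivalent,
$$N^2\le C\int_{D\times[1/2,3/2]}|\phi|^2. \tag{5.3}$$

Fix a small $\delta$ and a large $K$. Choose a cutoff $\chi$ supported in $2D$, at distance at least $\delta$ from $L$, and equal to $1$ on $D$ outside the $2\delta$-neighbourhood of $L$. The region where $\chi\neq1$ contributes at most $C\delta^2N^2$ to (5.3). For $y\in[1/2,3/2]$, (2.2) gives
$$\int\chi|\phi|^2(\cdot,y)=\int\chi|\phi|^2(\cdot,K)-2\int_y^K\!\!\int\chi\big(\langle\phi,B\rangle-3\det\phi\big).$$
The first term on the right is at most $CN^2/K^2$.

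By the Caccioppoli inequality, $\nabla\phi$ and $P$ have $L^2$ norm at most $C_KN$ on $2D\times[1/2,K]$. Since $P$ is the cofactor matrix of $\phi$, we have $|\det\phi|\le|P|^{3/2}$. The determinant term is therefore at most $C_KN^{3/2}$.

For the remaining term, (5.1) gives
$$h_1h_2\langle\phi,B\rangle=-\langle h_1\phi_1,\nabla_\theta\psi_2\rangle+\langle h_2\phi_2,\nabla_\theta\psi_1\rangle+\langle\phi_3,[\psi_1,\psi_2]\rangle .$$
Integrate by parts in $\theta$ and use Lemma 5.1. On the support of $\chi$, the rescaled $h_j$ are at least $\delta/C$. So this term is at most $C_\delta\int(|\phi|+|\nabla\phi|)\le C_{K,\delta}N$.

Altogether,
$$N^2\le C(\delta^2+K^{-2})N^2+C_{K,\delta}(N^{3/2}+N).$$
Choosing $\delta$ and $K$ so that $C(\delta^2+K^{-2})\le1/2$ bounds $N$. ∎

The next estimate is local and scale-invariant. It combines a local form of the Weitzenböck formula of [MW1] with the traceless part of $\gamma$, a tensor used by Taubes [T1].

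**Proposition 5.3.** *Let $D_2\subset Y$ be a ball of radius $2$ with bounded geometry. Suppose that a solution on $D_2\times(0,2]$ satisfies (2.1) and $y|\phi|\le\Lambda$, and is invariant under a Killing field of $D_2$ whose length is comparable to $1$. Then*
$$\int_{D_1\times(0,1)}\big(|F|^2+|\nabla\phi|^2\big)\le C.$$
*Moreover, on $D_1\times(0,y_1]$ there is a unique gauge in which $\phi$ is symmetric and positive definite. In this polar gauge,*
$$|A-\omega|\le Cy(|F|+|\nabla\phi|),\qquad |(y\nabla,y\nabla_y)^j(A-\omega,\ \phi-e/y)|\le C_jy^{-3/4}.$$
*The constants and $y_1>0$ depend only on the stated bounds.*

*Proof.* **Step 1: an estimate on each ray.** Put $\hat\gamma=\gamma-g/y^2$. Let $\tau$ be the traceless part of $\gamma$, and put $\nu=|\phi|/\sqrt3$ and $w=\nu-1/y$. On a ray $\{x\}\times(0,1]$ let $I=1+\int_0^1|B|\,dy$.

Since $\gamma_{ij}'=\langle\phi_i,B_j\rangle+\langle B_i,\phi_j\rangle-2\delta_{ij}\det\phi$,
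$$|\tau(y)|\le C+C\int_y^1|B|\,\frac{dz}z. \tag{5.4}$$
Thus $y|\tau|\le CI$ and $\int_0^1|\tau|\le CI$.

Let $y_*$ be the first zero of $\det\phi$, or $1$ if there is none. For $y<y_*$ we have $\det\phi=\nu^3+O(\nu|\tau|)$. Hence $w'=-(\nu+1/y)w+O(|B|+|\tau|)$. Since $yw\to0$ at $0$,
$$|w(y)|\le\frac Cy\int_0^y z\,(|B|+|\tau|)\,dz\qquad(y\le y_*). \tag{5.5}$$
This gives $|w(y_*)|+\int_0^{y_*}|w|/y\le CI$.

If $\det\phi(y_*)=0$, then $\nu^2\le|\tau|$ there. So $1/y_*\le|w|+\nu\le CI+(CI/y_*)^{1/2}$, and hence $1/y_*\le CI$.

Now use $|\hat\gamma|\le|\tau|+C|w|/y$ below $y_*$, and $|\hat\gamma|\le C/y^2$ above it. We obtain
$$\int_0^1|\hat\gamma|\,dy\le CI. \tag{5.6}$$

**Step 2: the energy.** Let $J=2\langle\phi,B\rangle+\mathrm{scal}/y$. By (2.1), $J\to0$ as $y\to0$. We have
$$\langle\phi,\operatorname{curl}E\rangle=|E|^2+\nabla_i\nabla_j\gamma_{ij}-\tfrac12\Delta_Y\operatorname{tr}\gamma .$$
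Together with (2.2) and (2.4), this gives
$$\partial_yJ=2|B|^2+|E|^2+|\nabla\phi|^2+\langle\mathrm{Ric},\hat\gamma\rangle+\nabla_i\nabla_j\hat\gamma_{ij}-\Delta_Y\operatorname{tr}\hat\gamma .$$
Multiply by $\zeta^4$, where $\zeta$ is a cutoff in $D_2$ equal to $1$ on $D_{3/2}$, and integrate over $0<y<1$. By (I), $J$ is bounded at $y=1$. Moving both derivatives onto $\zeta^4$ and using (5.6),
$$\int\zeta^4(|F|^2+|\nabla\phi|^2)\le C+C\int\zeta^2|B| .$$
Cauchy–Schwarz gives the energy bound on $D_{3/2}$.

**Step 3: pointwise bounds.** A ball of radius $y/2$ at small height $y$ has at least $1/(Cy)$ disjoint translates under the Killing field. Its energy is therefore at most $Cy$. Interpolation with (I) gives $|F|+|\nabla\phi|\le Cy^{-5/3}$.

Now (5.4) and (5.5) give $|y^2\gamma-g|\le Cy^{1/3}$ for $y\le y_*$. This bounds $y_*$ from below, and shows that $\phi-e/y=O(y^{-2/3})$ in the polar gauge.

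In that gauge let $a=A-\omega$, viewed as an antisymmetric matrix. The antisymmetric part of $\nabla^A_\mu\phi$ is $\frac12(a_\mu\phi+\phi a_\mu)$. For $\mu=y$ it is also the antisymmetric part of $B$. Hence $|a|\le Cy(|F|+|\nabla\phi|)\le Cy^{-2/3}$.

These formulas express $a$ and $\phi$ through gauge-invariant tensors. So (I) bounds all scaled derivatives of $ya$ and $y\phi$. One more interpolation gives the exponent $-3/4$. ∎

## 6. Existence for the metrics $g_t$

Let $H$ be the group generated by the torus and by $(z_1,z_2)\mapsto(\bar z_1,\bar z_2)$. It acts by orientation-preserving isometries of every $g_t$. Identify the Euclidean bundles $(TS^3,g_t)$ by positive square roots. Let $\Theta$ be the flat connection $\omega+e$ of the round metric. For $\Theta$ we have $\langle\psi_1,\psi_2\rangle=-1$.

**Proposition 6.1.** *For every $t\ge0$ there is an $H$-invariant Nahm pole solution for $g_t$ that converges to $\Theta$.*

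*Proof.* Fix a compact interval $[0,t_1]$ and a small $\delta>0$. Choose invariant reference pairs, smooth in $t$, equal to $(\omega,e/y)$ for $y\le1$ and to $(\Theta,0)$ for $y\ge2$.

Let $\mathcal C_t$ consist of their $H$-invariant perturbations, including $dy$ components, in the closure of $C_c^\infty$ under a weighted $C^{2,1/2}$ norm. Near $0$ the norm is scale-invariant with weight $y^{-1+\delta}$. Near $\infty$ it is cylindrical with weight $e^{-\delta y}$. We use invariant $C^{3,1/2}$ gauge transformations tending to $1$, with weights $y^\delta$ and $e^{-\delta y}$.

**The Fredholm problem.** The zero modes at infinity are given by $H^0(S^3;\Theta)$ and $H^1(S^3;\Theta)=0$. The parallel sections of $\Theta$ form one of the two three-dimensional spaces of Hopf vector fields. The torus fixes only a line in it, spanned by one of $\xi_1\pm\xi_2$, and conjugation reverses that line. So there are no $H$-invariant zero modes.

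By (II) and [LM], the gauge-fixed linearisation is Fredholm on invariant fields. The gauge Laplacian $d_A^*d_A-[\Phi_\mu,[\Phi_\mu,\cdot]]$ is positive, has indicial roots $-1$ and $2$, and has no invariant zero modes at infinity. It is therefore invertible. The gauge group acts freely because of the Nahm pole.

The usual slice construction [DK, §4.2; H2, §6] now makes (KW) a smooth family of Fredholm sections over Banach manifolds. Every zero can be put in Coulomb gauge relative to a smooth pair that equals the reference near $y=0$. By (II), it is a Nahm pole solution in the sense of §2.

**The degree at $t=0$.** A zero has $k=1/2$ by Stokes' theorem. By Theorem A it is related to $(\omega+ue,ve)$ by some gauge transformation $\mathbf g$. We check that $\mathbf g$ lies in our gauge group.

It tends to $1$ at $y=0$. It is $H$-invariant because stabilisers are trivial. Each point off $L$ is fixed by an element of $H$ that acts on the fibre by a half-turn about $e_3$. By continuity, $\mathbf g$ is a rotation about $e_3$. Its limit at infinity is parallel and torus-invariant, so it is also a rotation about a Hopf field orthogonal to $e_3$. The limit is therefore $1$. The required decay rates follow from those of the two solutions.

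So there is exactly one zero. Its kernel vanishes by Proposition 4.1. By formal self-adjointness, a cokernel element also solves $\mathcal D=0$. It is $O(y^{-1+\varepsilon})$ at $0$ and decays exponentially, since there are no indicial roots in $(-1,1)$ and no invariant zero modes. It too vanishes. Thus the index is $0$ and the mod $2$ degree is $1$.

**Compactness.** Take a sequence of zeros with $t\in[0,t_1]$. Near $y=0$, Propositions 5.2 and 5.3 bound them in the polar gauge, with all scaled derivatives and with the better weight $y^{-3/4}$.

Continue this gauge by parallel transport in $y$. By (I) and (2.5), the solutions are uniformly bounded away from $y=0$ and approach their flat limits at a uniform exponential rate. These limits differ from $\Theta$ by invariant gauge transformations that are bounded in every $C^j$ and invariantly homotopic to $1$. After passing to a subsequence, we remove them by a convergent sequence of gauge transformations supported in $y\ge1$. For small $\delta$, Arzelà–Ascoli gives convergence in the norm of $\mathcal C_t$.

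The zero set over $[0,t_1]$ is thus compact. The mod $2$ degree is independent of $t$ [S], so there is a zero for every $t$. ∎

## 7. Proof of Theorem B

### 7.1 The limit

Let $t\to\infty$ in Proposition 6.1. By §5, a subsequence converges modulo gauge, smoothly on $(S^3\setminus L)\times(0,\infty)$. Pull the limit back by
$$(\theta,\alpha_1,\alpha_2)\mapsto(\theta,n\alpha_1,m\alpha_2).$$
The limiting metric pulls back to the round metric. We obtain an $H$-invariant solution $(A,\phi)$ with exponential decay of $\phi$, and with
$$y|\phi|\le\Lambda,\qquad|\psi_1|\le n,\qquad|\psi_2|\le m,\qquad\lim_{y\to\infty}\langle\psi_1,\psi_2\rangle=-mn. \tag{7.1}$$

Let $d$ be the distance to $L$ in $S^3$. Proposition 5.3 applies at scale $d/C$ for all large $t$, with constants independent of $d$. Its conclusions pass to the limit. In particular, for $y\le d/C$,
$$y\,|(y\nabla,y\nabla_y)^j(A-\omega,\ \phi-e/y)|\le C_j(y/d)^{1/4}. \tag{7.2}$$
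This is property 2.

We next extend the solution across $L_1\times(0,\infty)$; the case of $L_2$ is the same. The Caccioppoli inequality bounds $F$ and $\nabla\phi$ in $L^2$ locally near this surface, uniformly in $t$. For $g_t$, (5.1) gives
$$\big||\psi_2|-1\big|\le\int_0^\theta h_2|F|\le C\theta\Big(\int_0^\theta|F|^2\,\theta'd\theta'\Big)^{1/2}.$$
Hence, for the lifted limit, $|\psi_2|\to m$ in $L^2_{\rm loc}(dy)$ as $\theta\to0$. The holonomy $\exp(-2\pi\psi_2)$ around the surface therefore tends to $1$.

By the theorem of Sibner and Sibner [SS], a connection with $L^2$ curvature and trivial limit holonomy around a surface extends across it as a $W^{1,2}$ connection. The field $\phi$ is bounded with $L^2$ derivative, so it also extends in $W^{1,2}$. The extended pair is a weak solution, and is smooth in Coulomb gauge by elliptic regularity.

By (5.1), $\psi_2$ extends smoothly, with $|\psi_2|=m$ on the surface. Now (I) applies everywhere, and property 1 follows.

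### 7.2 The singularity along the link

Rescale by $\lambda\to0$ at a point of $L_1\times\{0\}$. By (I), a subsequence converges to a smooth solution on $\mathbb R^3\times(0,\infty)$. Use the coordinates $x=\alpha_1/\lambda$, $\beta=\alpha_2$ and $r=\theta/\lambda$.

The limit is invariant in $x$ and $\beta$, and $A_x=\lim\lambda\psi_1=0$. The half-turn symmetry gives it the form
$$A=\psi\,d\beta+a\,t_3,\qquad\phi=Z\,dx+W\,d\beta+f\,t_3\,dr\qquad(r>0).$$
Here $a=a_rdr+a_ydy$ and $f$ are real. The fields $\psi,Z,W$ take values in $t_3^\perp=\mathbb C$, with $t_1=1$ and $t_2=i$. The bounds (7.1) and (7.2) persist, with $d=r$.

**Lemma 7.1.** *Up to gauge, the limit is Witten's model solution*
$$A=-r\,\partial_rU_m\,t_1d\beta,\qquad\phi=-\partial_yU_m\,t_1dx+e^{U_m}\Big(t_2\,d\beta+t_3\frac{dr}r\Big),$$
*where $e^{U_m}=m/\sinh(m\sigma)$ and $\sinh\sigma=y/r$.*

This is the solution of charge $m-1$ in [MW2, §2], written in a rotation-invariant gauge.

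*Proof.* With $D=d+ia$, equations (2.2) include
$$D_rW=-if\psi,\quad D_yW=-irfZ,\quad r\partial_r(rf)\,t_3=-[\psi,W],\quad\partial_y(rf)\,t_3=-[Z,W], \tag{7.3}$$
$$D_y\psi=rD_rZ,\qquad rD_yZ=-D_r\psi+ifW. \tag{7.4}$$
Put $V=W+\sqrt{-1}\,rf\,t_3$ in the complexified Lie algebra. Then (7.3) says
$$r\nabla_rV=-\sqrt{-1}\,[\psi,V],\qquad\nabla_yV=-\sqrt{-1}\,[Z,V]. \tag{7.5}$$
So $V$ never vanishes for $r>0$, and $|W|^2-r^2f^2$ is constant. Letting $y\to\infty$ shows that the constant is zero.

We may therefore choose a gauge with $rf=e^U$ and $W=ie^U$. By (7.3),
$$\psi=-r(U_r+ia_r),\qquad Z=-(U_y+ia_y).$$
Substitute these into (7.4). Using the operators of the half-space $\mathbb R^3_+$ with coordinates $(r,\beta,y)$, we get
$$d(e^{-U}a)=0,\qquad\operatorname{div}(e^Ua)=0,\qquad\Delta U=e^{2U}/r^2+|a|^2 .$$
Write $a=e^Udp$ and $Q=e^Up$. Then $\Delta Q=(\Delta U+|\nabla U|^2)Q$. Thus $|Q|$ is subharmonic for $r>0$.

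We claim that $Q$ and $U-U_m$ are bounded and vanish on $\{y=0,\ r>0\}$. There are three regions to consider.

*Near the boundary.* By (7.2), $e^U=(r/y)(1+O((y/r)^{1/4}))$ and $|a|\le Cy^{-1}(y/r)^{1/4}$. Hence $p$ is constant on $y=0$, and we normalise it to vanish there. Both $Q$ and $U-U_m$ are then $O((y/r)^{1/4})$.

*Where $r$ and $y$ are comparable.* By (7.1), $|\nabla U|+|a|\le C/y$. So the bounds propagate along circular arcs.

*Near the axis.* In a radially parallel frame, (5.1) and (I) give $\psi=\psi|_{r=0}+O(r^2/y^2)$. The first equation in (7.5) is thus a regular singular system with exponents $0,\pm m$. Since $V\to0$ as $r\to0$, it is a multiple of $r^m(V_0+O(r^2/y^2))$, where $V_0$ is a unit eigenvector. It follows that $rU_r=m+O(r^2/y^2)$. The same holds for $U_m$, so $U-U_m$ is bounded.

Since $|\psi|\le m$, we also get $a_r=O(1/y)$ near the axis. There $U$ increases with $r$, so integrating $Q_r=U_rQ+a_r$ towards the axis bounds $Q$. The claim follows.

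The axis is a polar set in $\mathbb R^3$. A bounded subharmonic function on its complement in $\mathbb R^3_+$ that vanishes on the punctured boundary plane is therefore nonpositive. Hence $Q=0$ and $a=0$.

Now $U$ and $U_m$ both solve $\Delta U=e^{2U}/r^2$. For $U_m$ this holds because $\sigma$ is harmonic and $|\nabla\sigma|=1/r$. So $|U-U_m|$ is subharmonic, and $U=U_m$. ∎

The limit does not depend on the subsequence. The same argument applies along $L_2$, so property 3 holds.

### 7.3 The instanton number

We first show that $\psi_1\to0$ at $L_1\times\{0\}$. Let $M$ be the upper limit of $|\psi_1|$ there. Choose points realising $M$, and rescale each to height $1$. By Lemma 7.1 and (7.2), a subsequence of the rescaled solutions converges to the model solution or to the plain Nahm pole.

The rescaled $\psi_1$ converge as well, by the linear elliptic equation in Lemma 5.1. Since $h_1'\to0$, (5.2) shows that the limit has subharmonic norm. This norm attains its maximum $M$ in the interior. So it is constant, and the limit commutes with $\phi$. Since $\phi$ is invertible off the axis, $M=0$. Likewise $\psi_2\to0$ at $L_2\times\{0\}$.

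Let $\rho$ be the distance to $L\times\{0\}$. Let $\chi_\lambda=\chi(\rho/\lambda)$ vanish for $\rho\le\lambda$ and equal $1$ for $\rho\ge2\lambda$. The instanton number is the improper integral
$$k=-\frac1{8\pi^2}\lim_{\lambda\to0}\int\chi_\lambda\langle E,B\rangle .$$
Choose $\zeta(\theta)$ equal to $0$ near $0$ and to $1$ near $\pi/2$. On the $(\theta,y)$ strip put
$$\eta=\langle\psi_1,d_A\psi_2\rangle-d\big(\zeta\langle\psi_1,\psi_2\rangle\big).$$
By (5.1), $h_1h_2\langle E,B\rangle=\partial_\theta\eta_y-\partial_y\eta_\theta$. Apply Stokes' theorem to $\chi_\lambda\eta$. There are four contributions.

* **The sides.** Here $\eta$ vanishes, because $d_A\psi_j=0$ where $\xi_j=0$.
* **The end $y=\infty$.** It contributes $\lim\langle\psi_1,\psi_2\rangle=-mn$.
* **The end $y=0$.** For the Levi-Civita connection, $\eta=0$. Write $\psi_j=\psi_j^0+(A-\omega)(\xi_j)$, and integrate by parts in $\theta$ in the terms $\langle\psi_1^0,\nabla_\theta\psi_2\rangle$ and $\partial_\theta(\zeta\langle\psi_1,\psi_2\rangle)$. The contribution at height $y$ is then at most
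$$C_\lambda\int|A-\omega|(1+|F|)\,d\theta\le C_\lambda\,y\int(1+|F|^2+|\nabla\phi|^2)\,d\theta,$$
with integrals over the support of $\chi_\lambda$. By Proposition 5.3 this tends to zero along a sequence.
* **The cutoff.** By Proposition 5.3 and (I), the shell $\lambda\le\rho\le2\lambda$ has $\int|F|^2\le C/\lambda$. Near $L_1$ this gives $\iint|d_A\psi_2|^2d\theta\,dy\le C$ over the shell. Hence $\iint|d\chi_\lambda||\eta|\le C\sup_{\rm shell}|\psi_1|\to0$. Near $L_2$ we have $\eta=-\langle d_A\psi_1,\psi_2\rangle$, and the same argument applies.

Including the factor $4\pi^2$ from the torus, $\int\chi_\lambda\langle E,B\rangle\to-4\pi^2mn$. Thus $k=mn/2$.

Pulling back by $z_2\mapsto\bar z_2$ and changing the sign of $\phi$ gives the second solution, with $k=-mn/2$. This proves Theorem B. ∎
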